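# A Larsen–Lunts theorem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a perfect field of characteristic $p$, we show that the class of a smooth proper variety in $K_0(\mathrm{Var})/(\mathbb L)$ determines the variety in the birational category of Kahn and Sujatha with Frobenius inverted. We assume neither resolution of singularities nor weak factorization. As applications, over every field of characteristic $p$ the class $\mathbb L$ is a zero divisor, and Kapranov's zeta function of some surface is irrational. If the field contains $\overline{\mathbb F}_p$, the Grothendieck ring is not reduced.

## 1. Introduction

A *variety* is an integral separated scheme of finite type over a field $k$. Let $K_0(\mathrm{Var}_k)$ be the Grothendieck ring of varieties, and put $\mathbb L=[\mathbb A^1]$.

### Previous results

In characteristic zero, Larsen and Lunts [LL03] proved that $K_0(\mathrm{Var}_k)/(\mathbb L)$ is free on the stable birational classes of smooth proper varieties. Their proof uses weak factorization. The theorem underlies several later results:

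- The ring is not a domain (Poonen [Po]).
- $\mathbb L$ is a zero divisor (Borisov [Bor]).
- Classes detect the birational types of non-uniruled varieties (Liu–Sebag [LS]).
- Kapranov's zeta function $\zeta_X(t)=\sum_n[\mathrm{Sym}^nX]t^n$ can be irrational [LL03, LL04, Sh].

Much less was known in characteristic $p$. There are cohomological measures [Na], and a measure with values in the Grothendieck ring of Chow motives with $\mathbb Z[1/p]$-coefficients [Bo11]. Annala, Satriano and Sundbo [ASS] construct measures such as the Hodge polynomial, assuming a weak form of resolution.

Poonen conjectured that his theorem holds in characteristic $p$. Borisov notes that his method does not appear to extend to that case, and Joshi [Jo, §2.3] leaves open whether $\mathbb L$ is a zero divisor there. For $p=11$ and $p\ge17$, zero divisors [Jo] and nilpotents [BCS] are known in the ring defined by Bittner's relations, which is only conjecturally $K_0(\mathrm{Var}_k)$. The note [BCS] asks whether $K_0(\mathrm{Var}_k)$ itself has nilpotents. Kapranov's question over finite fields, whether Dwork's rationality theorem lifts to the Grothendieck ring (see [LL04]), has to my knowledge also remained open.

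### New results

Let $k$ be perfect of characteristic $p$, and let $\mathrm{Sm}$ be the category of smooth $k$-varieties. Let $\mathcal B$ be the localization of $\mathrm{Sm}$ at

- dense open immersions,
- projections $Y\times\mathbb A^1\to Y$, and
- relative Frobenius maps $Y\to Y^{(p)}$.

Let $\operatorname{Tr}\mathcal B$ be the set of endomorphisms in $\mathcal B$ modulo the equivalence relation generated by $fg\sim gf$. Write $\langle f\rangle$ for the class of $f$.

**Theorem A.** *There is a ring homomorphism $\mu:K_0(\mathrm{Var}_k)/(\mathbb L)\to\mathbb Z[\operatorname{Tr}\mathcal B]$ with the following properties.*

1. *If $X$ is a smooth proper variety, then $\mu[X]=\langle\mathrm{id}_X\rangle$.*
2. *If $X$ is any variety of dimension $d$ and $U\subset X$ is a smooth dense open, then $\mu[X]-\langle \mathrm{id}_U\rangle$ is a combination of classes of endomorphisms of smooth varieties of dimension $<d$.*

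*Smooth proper varieties that are pairwise non-isomorphic in $\mathcal B$ have linearly independent classes in $K_0(\mathrm{Var}_k)/(\mathbb L)$.*

The category $\mathcal B$ has a concrete meaning. Before Frobenius is inverted, the morphisms from $U$ to a smooth proper $Y$ are the $R$-equivalence classes $Y(k(U))/R$ [KS]. Inverting Frobenius takes a colimit over Frobenius twists, so $\mathcal B(U,Y)=Y(k(U)_{\rm perf})/R$. Thus, for smooth proper varieties, $[X]\equiv[Y] \bmod \mathbb L$ gives bijections $X(F)/R\cong Y(F)/R$ for all perfect fields $F\supset k$. The proofs do not use this description.

**Theorem B.** *Let $k$ be algebraically closed of characteristic $p$. Suppose $\sum a_i[X_i]\in(\mathbb L)$, where the $X_i$ are varieties of dimension $\le d$. Let $Z$ be a non-uniruled variety of dimension $d$. Then the sum of those $a_i$ for which $k(X_i)_{\rm perf}\cong k(Z)_{\rm perf}$ over $k$ is zero.*

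**Theorem C.** *For every field $k$ of characteristic $p$, the class $\mathbb L$ is a zero divisor in $K_0(\mathrm{Var}_k)$.*

**Theorem D.** *For every field $k$ of characteristic $p$ there are a smooth projective surface $X$ and a ring homomorphism from $K_0(\mathrm{Var}_k)$ to a field under which $\zeta_X(t)$ is not rational.*

**Theorem E.** *If $k\supset\overline{\mathbb F}_p$, then $K_0(\mathrm{Var}_k)$ contains a nonzero element of square zero.*

Theorem A is weaker than the literal Larsen–Lunts statement. Stably birational varieties are isomorphic in $\mathcal B$, but I do not prove that a congruence modulo $\mathbb L$ implies stable birationality, and $\mu$ does not see purely inseparable maps. Theorems C, D and E concern the ordinary Grothendieck ring, with no extra relations.

### Method

Bondarko [Bo13] defines weights without resolution of singularities. He generates a weight structure from *all* regular schemes, proper or not, and tests positivity of weights at points. Related weight structures appear in [BK].

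We apply this idea to a category of birational cdh motives without transfers. Temkin's inseparable local uniformization shows that smooth varieties generate this category. A computation over valuation rings shows that they have weight zero. Every variety then has an Euler characteristic in $K_0$ of the linearization of $\mathcal B$, and $\mu$ is its Hattori–Stallings trace.

In §§2–4, $k$ is perfect of characteristic $p$, and all rings are $k$-algebras.

## 2. Preliminaries on cdh sheaves

A *presheaf* is a contravariant functor from finite type $k$-schemes to the derived $\infty$-category $D(\mathbb Z)$, indexed cohomologically. We extend it to quasi-compact quasi-separated (qcqs) $k$-schemes so that it is *finitary*: $E(\lim X_i)=\operatorname{colim}E(X_i)$ for cofiltered systems with affine transition maps. We write $E(A)$ for $E(\operatorname{Spec}A)$.

A presheaf is *bounded below* if its values lie in $D^{\ge a}$ for a fixed $a$. It is a *cdh sheaf* if $E(\emptyset)=0$ and it sends Nisnevich squares and abstract blow-up squares to cartesian squares. We use two facts from [EHIK, §2.1] and [GK].

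**(F1)** A cdh sheaf has the same property for such squares of qcqs schemes, finitely presented or not. In particular, it is nil-invariant and satisfies Mayer–Vietoris for covers by two closed subschemes.

**(F2)** The cdh topos of a qcqs scheme $S$ has enough points, and they are the henselian valuation rings over $S$. Hence sheafification $L_{\rm cdh}$ does not change values on these rings. Also, a bounded below finitary cdh sheaf on $S$-schemes that vanishes on them is zero.

Sheafification preserves the property of having values in $D^{\ge a}$.

**Lemma 2.1.** *Let $E$ be a bounded below cdh sheaf. Let $f:Q\to X$ be a separated, universally closed map of qcqs schemes that is an isomorphism outside a closed subscheme $Z\subset X$. Then $E(X)\simeq E(Q)\times_{E(Q_Z)}E(Z)$.*

*Proof.* The total fibre of the square, base changed to a variable $X$-scheme, is a bounded below finitary cdh sheaf. By (F2) we may assume that $X$ is the spectrum of a valuation ring. If $Z=X$ the claim is trivial.

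Otherwise the valuative criterion gives a section $s$ of $f$, which is a closed immersion. Then $Q=s(X)\cup Q_Z$ with intersection $s(Z)$. By (F1), $s^*$ identifies the fibre of $E(Q)\to E(Q_Z)$ with that of $E(X)\to E(Z)$. Since $s^*f^*=\mathrm{id}$, the claim follows. ∎

**Lemma 2.2.** *Let $X$ be an integral qcqs scheme whose function field $K$ has finite transcendence degree over $k$. Let $E$ be a cdh sheaf with $E(V)\simeq E(K)$ for every valuation ring $V$ of $K$. Then $\operatorname{colim}E(X')\simeq E(K)$, where $X'$ runs over the blow-ups of $X$ in nonzero ideals of finite type.*

*Proof.* The Riemann–Zariski space $\lim X'$ is an irreducible spectral space of finite Krull dimension, and its local rings are valuation rings of $K$ [EHIK, §§2.2–2.3]. Each quasi-compact open comes from some $X'$. Taking the colimit of $E$ over the models of such an open defines a sheaf whose stalks are the $E(V)$.

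This sheaf maps to the presheaf with value $E(K)$ on all nonempty opens, which is a sheaf by irreducibility. The map is an equivalence on stalks. Sheaves on a spectral space of finite Krull dimension are hypercomplete [CM, Theorem 3.12], so it is an equivalence. ∎

The next consequence of Temkin's theorem is known; see [AD].

**Lemma 2.3.** *A perfect valuation ring $V$ is a filtered union of smooth $k$-subalgebras.*

*Proof.* Let $A\subset V$ be finitely generated. By [Te, Theorem 1.3.2], there are a finite purely inseparable extension $K'$ of $\operatorname{Frac}A$ and an affine model of $K'$ over $\operatorname{Spec}A$ on which the unique extension of the valuation is centred at a smooth point. Since $V$ is perfect, $K'\subset\operatorname{Frac}V$. A smooth affine neighbourhood of the centre gives a smooth algebra between $A$ and $V$. ∎

## 3. Birational cdh motives

Let $\mathcal D$ be the category of cdh sheaves that invert universal homeomorphisms and all projections $X\times\mathbb A^1\to X$ and $X\times\mathbb G_m\to X$. The perfection $X_{\rm perf}$ is a limit of Frobenius twists of $X$, so $E(X)\simeq E(X_{\rm perf})$ for $E\in\mathcal D$.

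The category $\mathcal D$ is the right orthogonal of a set of compact presheaves, and this set is stable under tensoring with representables. Hence $\mathcal D$ is a stable symmetric monoidal localization of the category of presheaves. The images $M(X)$ of the representables are compact, and
$$\operatorname{Hom}(M(X),E[i])=H^iE(X),\qquad M(X)\otimes M(Y)=M(X\times Y).$$

**Proposition 3.1.** *Let $E\in\mathcal D$.*

1. *$E(Y)\simeq E(k(Y))$ for $Y\in\mathrm{Sm}$, and $E(K)\simeq E(K(t))$ for every field $K$.*
2. *$E(V)\simeq E(\operatorname{Frac}V)$ for every valuation ring $V$.*
3. *Suppose $E$ vanishes on smooth varieties of dimension $<d$. Then it vanishes on all finite type schemes of dimension $<d$, and $E(X)\simeq E(k(X))$ for every variety $X$ of dimension $d$.*

*In particular, the objects $M(Y)$ with $Y\in\mathrm{Sm}$ generate $\mathcal D$.*

*Proof.* (1) Let $Z\subset Y$ be smooth and closed of codimension $c\ge1$, with normal bundle $N$. By homotopy purity [MV, Theorem 3.2.23], the maps $E(Y)\to E(Y\setminus Z)$ and $E(N)\to E(N\setminus Z)$ have the same fibre.

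Locally on $Z$, the scheme $N\setminus Z$ is covered by $c$ opens whose intersections all have the form $Z\times\mathbb G_m^a\times\mathbb A^{c-a}$. So $E(N\setminus Z)\simeq E(Z)\simeq E(N)$, and the fibre vanishes.

Since $k$ is perfect, every proper closed subset of $Y$ has a smooth stratification. Therefore $E$ inverts dense open immersions in $\mathrm{Sm}$, which proves the first claim. Applying it to $Y\times\mathbb A^1$ and passing to colimits proves the second.

(2) We may replace $V$ by $V_{\rm perf}$. Now use Lemma 2.3 and (1).

(3) Suppose $E$ vanishes in dimensions $<e$, and let $X$ be a variety of dimension $e$. Abstract blow-up squares give $E(X)\simeq E(X')$ for every blow-up $X'$. So $E(X)\simeq E(k(X))$ by (2) and Lemma 2.2. If $e<d$, this is zero. By (F1), $E$ then vanishes on all finite type schemes of dimension $e$. Induction on $e$ finishes the proof. ∎

The main technical step is a converse.

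**Proposition 3.2.** *Let $E$ be a bounded below cdh sheaf with $E(X)\simeq E(X_{\rm perf})$ for all $X$. Suppose that*

- *(i) $E(V)\simeq E(\operatorname{Frac}V)$ for every henselian valuation ring $V$;*
- *(ii) $E(K)\simeq E(K(t))$ for every field $K$.*

*Then $E\in\mathcal D$.*

*Proof.* Universal homeomorphisms induce isomorphisms on perfections [BS, Lemma 3.8], so $E$ inverts them. Let $U$ be $\mathbb A^1$ or $\mathbb G_m$, and let $N(X)$ be the cofibre of $E(X)\to E(U_X)$. We must show that $N=0$.

**Step 1.** *If $C$ is an integral qcqs scheme whose local rings are valuation rings, and $\eta$ is its generic point, then $E(C)\simeq E(\eta)$.*

Consider the map $E(C')\to E(C'_\eta)$ of bounded below sheaves on the small Nisnevich site of $C$. The henselized local rings of étale $C$-schemes are henselian valuation rings $W$. On stalks the map is $E(W)\to E(\operatorname{Frac}W)$, which is an equivalence by (i).

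In particular, (i) holds for all valuation rings. With (ii), we also get that $N(K)=0$ and $E(K)\simeq E(\mathbb P^1_K)$ for fields $K$.

**Step 2: reduction to rank one.** This step follows the excision method of [BM, EHIK].

By (F2) and invariance under perfection, it suffices to show that $N(V)=0$ for perfect henselian valuation rings $V$. Such a ring is the filtered union of its intersections with the relatively algebraically closed subfields of $\operatorname{Frac}V$ of finite transcendence degree over $k$. These intersections are again perfect and henselian. So we may assume that $\operatorname{Frac}V$ has finite transcendence degree, and hence that $V$ has finite rank.

Let $\mathfrak p\subset V$ be a prime. We claim that for every qcqs $V$-scheme $T$,
$$E(T)\simeq E(T_{V_{\mathfrak p}})\times_{E(T_{\kappa(\mathfrak p)})}E(T_{V/\mathfrak p}).$$
By (F2) we may take $T=\operatorname{Spec}W$ with $W$ a valuation ring. The image of $T$ in the totally ordered set $\operatorname{Spec}V$ is an interval, because $W$ is flat over the image of $V$.

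- If the interval omits $\mathfrak p$, then one of $T_{V_\mathfrak p}$ and $T_{V/\mathfrak p}$ equals $T$, and the remaining two schemes are empty.
- If it contains $\mathfrak p$, then $T_{V_\mathfrak p}\to T$ and $T_{\kappa(\mathfrak p)}\to T_{V/\mathfrak p}$ are, up to nilpotents, nonempty localizations of spectra of valuation rings. By Step 1, $E$ inverts both.

This proves the claim. Apply it to $\operatorname{Spec}V$ and to $U_V$. The rings $V_\mathfrak p$ and $V/\mathfrak p$ are perfect and henselian, so by induction we may assume that $V$ has rank one. Let $K$ be its fraction field and $\kappa$ its residue field.

**Step 3: tree models.** The absolute value of $K$ extends uniquely to $\overline K$. Let $K'/K$ be a finite Galois extension, with group $G$, valuation ring $W$ and residue field $\lambda$. A *disc* is a set $D=\{x\in\overline K:|x-a|\le|r|\}$ with $a,r\in W$ and $r\ne0$. It has the coordinate $t_D=(t-a)/r$, which is well defined up to an affine change over $W$.

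Let $\mathcal T$ be a finite $G$-stable set of discs that contains the unit disc $D_0$ and is closed under joins. Here the join of two discs is the smallest disc containing both. Let $\mathcal X$ be the closure of $\mathbb A^1_{K'}$ in $\mathbb A^1_W\times\prod_{D\ne D_0}\mathbb P^1_W$, embedded by $t$ and the $t_D$. This is the usual semistable model attached to $\mathcal T$. It carries a $G$-action, is projective over $\mathbb A^1_W$, and has the following description.

- Its special fibre is a tree of lines $C_D$, with $C_{D_0}=\mathbb A^1_\lambda$ and $C_D=\mathbb P^1_\lambda$ otherwise.
- For $D\ne D_0$, let $D^+$ be the next larger disc in $\mathcal T$, of radius $|r^+|$. The point $\infty\in C_D$ is attached to the point of $C_{D^+}$ given by the residue class containing $D$. Distinct discs have distinct attaching points.
- At a smooth point of the special fibre lying on $C_D$, the local ring is a localization of $W[t_D]$.
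- At a node, the local ring is a localization of $W[u,v]/(uv-r/r^+)$, where $u=(t-a)/r^+$ and $v=r/(t-a)$.

*Given nonzero $f_1,\dots,f_n\in V[t]$, we can choose $K'$ and $\mathcal T$ so that the ideal $(f_1,\dots,f_n)$ is invertible on $\mathcal X$.*

Since $K$ is perfect, we can take $K'$ to contain all roots of the $f_j$. Start with $D_0$ and the joins of all pairs of distinct integral roots. Then the open disc reducing to a smooth closed point contains at most one root $b$, and the open annulus reducing to a node contains none.

At each such point, after possibly exchanging $i$ and $j$, we can therefore write
$$f_i/f_j=(\text{unit})\cdot cz^m,\qquad c\in K'^\times,\quad m\ge0.$$
Here $z=u$ at a node, $z=(t-b)/r$ if the open disc contains a root $b$, and $m=0$ otherwise. Whenever $m>0$ and $|cz^m|$ takes the value $1$ on the open disc or annulus, enlarge $K'$ and add the disc $|z|\le|c|^{-1/m}$. This adds finitely many discs, and $\mathcal T$ remains Galois stable and closed under joins.

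After these additions, one of the following holds at each such point: $m=0$; or $|c|\le1$; or the point is a node and $|c(r/r^+)^m|\ge1$. In each case $f_i/f_j$ or its inverse is regular. So the ideal is invertible along the special fibre. It is also invertible on the generic fibre, which is a regular curve.

**Step 4.** *Let $Q$ be the part of $\mathcal X/G$ lying over $U_V$. Then $E(U_V)\simeq E(Q)$.*

The quotient exists because $\mathcal X$ is quasi-projective over $W$. The map $Q\to U_V$ is separated and universally closed, and it is an isomorphism over $K$. Let $T$ be the part of the special fibre of $\mathcal X$ lying over $U_\kappa$.

For any $G$-stable closed subscheme $T'$ of $T$, the map $T'/G\to Q$ is a universal homeomorphism onto its closed image. By Lemma 2.1, it therefore suffices to show that $E(U_\kappa)\simeq E(T/G)$.

We remove the leaves of $T$ one orbit at a time. Let $C_D$, with $D\ne D_0$, be a leaf with stabilizer $H$. Its conjugates are pairwise disjoint, and each meets the rest $T'$ of the tree only at $\infty$. Up to universal homeomorphism, $T/G$ is thus the union of $T'/G$ and $C_D/H$, meeting in $\operatorname{Spec}\lambda^H$.

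The curve $C_D/H$ is normal and projective, with perfect constant field $\lambda^H$. It has genus zero by Lüroth's theorem, and the image of $\infty$ is a rational point. Hence $C_D/H\cong\mathbb P^1_{\lambda^H}$. By Step 1 and (F1), the restriction $E(T/G)\to E(T'/G)$ is an equivalence.

At the end we reach $U_\lambda/G$. This equals $U_\kappa$, because $\lambda^G/\kappa$ is purely inseparable and $\kappa$ is perfect. The composite of the restrictions is left inverse to the pullback from $U_\kappa$, so that pullback is an equivalence.

**Step 5.** Consider
$$H^iE(V)\to H^iE(U_V)\to H^iE(K(t)).$$
The composite is bijective by (i) and (ii). Let $\alpha$ lie in the kernel of the second map. By Step 1 and Lemma 2.2, $\alpha$ vanishes on the blow-up $X'$ of $U_V$ in some ideal $(f_1,\dots,f_n)$.

Choose $\mathcal X$ as in Step 3. Its part over $U_V$ maps to $X'$. This map is $G$-invariant, since it is so at the generic point and $X'$ is separated. It therefore factors through $Q$, so $\alpha$ vanishes on $Q$. By Step 4, $\alpha=0$. Hence both maps are bijective, and $N(V)=0$. ∎

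Call a bounded below presheaf $P$ *admissible* if

- $P(V)\simeq P(\operatorname{Frac}V)$ for all perfect valuation rings $V$, and
- $P(K)\simeq P(K(t)_{\rm perf})$ for all perfect fields $K$.

Put $P^\sharp(X)=(L_{\rm cdh}P)(X_{\rm perf})$.

**Corollary 3.3.** *If $P$ is admissible, then $P^\sharp\in\mathcal D$, and $P\to P^\sharp$ is an equivalence on perfect fields. In particular, $P^\sharp(Y)\simeq P(k(Y)_{\rm perf})$ for $Y\in\mathrm{Sm}$.*

*Proof.* Perfection commutes with cofiltered limits and preserves Nisnevich squares. It turns abstract blow-up squares into squares as in Lemma 2.1. So $P^\sharp$ is a bounded below cdh sheaf that is invariant under perfection. By (F2), $P^\sharp(V)=P(V_{\rm perf})$ for every henselian valuation ring $V$. Now apply Propositions 3.2 and 3.1(1). ∎

## 4. The weight structure and the proof of Theorem A

By [Bo13, Proposition 1.3.5], which reformulates a theorem of Pauksztello, the compact objects $M(Y)[-q]$ with $Y\in\mathrm{Sm}$ and $q\ge0$ generate a weight structure $w$ on $\mathcal D$. These objects have weights $\le0$. An object $E$ has weights $\ge0$ exactly when $H^iE(Y)=0$ for all $i>0$ and all $Y\in\mathrm{Sm}$. By Proposition 3.1(1), this can be tested on perfect fields.

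The same proposition shows that $M$ induces a functor from $\mathcal B$ to the homotopy category of $\mathcal D$.

**Theorem 4.1.** *The motives of smooth varieties lie in the heart of $w$. More precisely, for $Y,Y'\in\mathrm{Sm}$,*
$$\operatorname{Hom}(M(Y),M(Y')[i])=\begin{cases}0&i>0,\\ \mathbb Z[\mathcal B(Y,Y')]&i=0.\end{cases}$$

*Proof.* By Proposition 3.1, the objectwise truncations $\tau^{\ge a}M(Y')$ are admissible. The map $M(Y')\to(\tau^{\ge1}M(Y'))^\sharp$ is classified by an element of $H^0$ of the target on $Y'$. The target has values in $D^{\ge1}$, so the map is zero. On perfect fields, however, it induces isomorphisms on $H^i$ for $i\ge1$. This proves the vanishing.

Next let $F$ be a presheaf of abelian groups on $\mathcal B$. Let
$$P_F(X)=\operatorname*{colim}_{X\to Y,\ Y\in\mathrm{Sm}}F(Y)$$
be its left Kan extension, formed in abelian groups. It agrees with $F$ on $\mathrm{Sm}$. Its values on $k(Y)$, $k(Y)_{\rm perf}$ and $k(Y)(t)_{\rm perf}$ all equal $F(Y)$. Passing to filtered unions and using Lemma 2.3, we see that $P_F$ is admissible. So $P_F^\sharp\in\mathcal D$, and its restriction to $\mathrm{Sm}$ is $F$, placed in degree zero.

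Let $\mathcal H=\operatorname{Hom}(M(-),M(Y'))$, a presheaf on $\mathcal B$. The counit $P_{\mathcal H}\to H^0M(Y')$ gives a map
$$P_{\mathcal H}^\sharp\to(\tau^{\ge0}M(Y'))^\sharp .$$
By the vanishing just proved, it is an equivalence on $\mathrm{Sm}$, and hence an equivalence. We obtain a map $M(Y')\to P_{\mathcal H}^\sharp$ that induces the identity of $\mathcal H$ on $H^0$.

We claim that the map $\operatorname{Hom}(\mathcal H,F)\to F(Y')$, $\varphi\mapsto\varphi(\mathrm{id})$, is bijective for every $F$. It is surjective because an element of $F(Y')$ gives a map $M(Y')\to P_F^\sharp$, and hence a map $\mathcal H\to F$. It is injective because $\varphi$ is recovered from the composite $M(Y')\to P_\mathcal H^\sharp\to P_F^\sharp$, which is classified by $\varphi(\mathrm{id})$. By Yoneda's lemma, $\mathcal H=\mathbb Z[\mathcal B(-,Y')]$. ∎

We will use the following result [Bo10, Theorem 4.3.2, Proposition 5.2.2, Theorem 5.3.1].

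**(W)** Let $\mathcal C$ be an idempotent complete triangulated category, generated as a thick subcategory by a full additive subcategory $\mathcal A$ with $\operatorname{Hom}(\mathcal A,\mathcal A[i])=0$ for $i>0$. Then $\mathcal C$ has a bounded weight structure whose heart is the idempotent completion of $\mathcal A$. Moreover, $K_0(\mathcal C)$ is the split Grothendieck group of this heart.

**Lemma 4.2.** *If $\langle\mathrm{id}_X\rangle=\langle g\rangle$ for an endomorphism $g$ of $Y$ in $\mathcal B$, then $X$ is a retract of $Y$. If $g=\mathrm{id}_Y$, then $X\cong Y$.*

*Proof.* Call $f:X\to X$ and $g:Y\to Y$ *shift equivalent* if there are $n\ge1$, $a:X\to Y$ and $b:Y\to X$ with
$$af=ga,\qquad bg=fb,\qquad ba=f^n,\qquad ab=g^n.$$
This is an equivalence relation, and it relates $vu$ to $uv$. So it holds whenever $\langle f\rangle=\langle g\rangle$. Now take $f=\mathrm{id}_X$. ∎

*Proof of Theorem A.* Let $\mathcal D^c$ be the category of compact objects of $\mathcal D$. For a separated finite type scheme $X$, choose an open immersion into a proper scheme $\overline X$, and put
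$$\chi(X)=[M(\overline X)]-[M(\overline X\setminus X)]\in K_0(\mathcal D^c).$$
Any two choices are dominated by the closure of $X$ in their product. Abstract blow-up squares then show that $\chi(X)$ is independent of the choice.

Let $Z\subset X$ be closed. Using $\overline X$ for $X\setminus Z$, and $Z\cup(\overline X\setminus X)$ for $Z$, gives $\chi(X)=\chi(Z)+\chi(X\setminus Z)$. Classes of proper schemes generate $K_0(\mathrm{Var}_k)$ additively, so $\chi$ is a ring homomorphism. It kills $\mathbb L$ because $M(\mathbb P^1)\simeq M(\operatorname{Spec}k)$.

By Proposition 3.1, Theorem 4.1 and (W), $K_0(\mathcal D^c)$ is the Grothendieck group of idempotent matrices $e=(e_{ij})$ over the linearization of $\mathcal B$. Put
$$\operatorname{tr}(e)=\sum_i\langle e_{ii}\rangle\in\mathbb Z[\operatorname{Tr}\mathcal B].$$
Since $\operatorname{tr}(ab)=\operatorname{tr}(ba)$, this defines a homomorphism on $K_0(\mathcal D^c)$. It is multiplicative for the product $\langle f\rangle\langle g\rangle=\operatorname{tr}(M(f)\otimes M(g))$. When $k$ is algebraically closed, this product is simply $\langle f\times g\rangle$.

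Set $\mu=\operatorname{tr}\circ\chi$. Property (1) is clear, and linear independence follows from Lemma 4.2.

For (2), take $\overline X$ integral. Let $\mathcal C$ be the thick subcategory generated by the $M(Y)$ with $Y$ smooth of dimension $<d$. By Proposition 3.1, both $M(\overline X\setminus X)$ and the cone of $M(U)\to M(\overline X)$ are left orthogonal to $\mathcal C^\perp$. They therefore lie in the localizing subcategory generated by $\mathcal C$. Being compact, they lie in $\mathcal C$ [Ne]. Applying (W) to $\mathcal C$ gives (2). ∎

## 5. Proof of Theorem B

We may assume that $Z$ is proper. Let $U\subset Z$ be a smooth dense open, and put $N=k(Z)_{\rm perf}$.

**Lemma 5.1.** *If $U$ is a retract in $\mathcal B$ of a smooth variety $Y$ with $\dim Y\le d$, then $k(Y)_{\rm perf}\cong N$.*

*Proof.* Define a presheaf by
$$P=\operatorname{coker}\Big(\bigoplus_{Z'\to Z}\mathbb Z[\operatorname{Hom}(-,Z')]\to\mathbb Z[\operatorname{Hom}(-,Z)]\Big).$$
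Here $Z'\to Z$ runs over the finite maps of varieties that either are not dominant or have separable degree $>1$. The valuative criterion gives $P(V)=P(\operatorname{Frac}V)$ for valuation rings $V$.

For a perfect field $F$, the group $P(F)$ is free on the $k$-embeddings $N\to F$ whose image is algebraically closed in $F$. Since $Z$ is not uniruled, every $k$-embedding $k(Z)\to F(t^{1/p^n})$ lands in $F$. Indeed, any other embedding would give a dominant family of nonconstant rational curves on $Z$; see [Ko, IV.1.3]. Also, $F$ is algebraically closed in $F(t)_{\rm perf}$. So $P(F)=P(F(t)_{\rm perf})$, and $P$ is admissible.

By Corollary 3.3, $Y\mapsto P(k(Y)_{\rm perf})$ is a functor on $\mathcal B$. It is nonzero on $U$, hence nonzero on $Y$. So $N$ embeds as a relatively algebraically closed subfield of $k(Y)_{\rm perf}$. Comparing transcendence degrees shows that the embedding is onto. ∎

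Conversely, an isomorphism $k(Y)_{\rm perf}\cong N$ gives $Y\cong U$ in $\mathcal B$. Indeed, embeddings of perfected function fields are given by dominant rational maps from Frobenius twists, so they induce morphisms in $\mathcal B$, compatibly with composition.

Let $X$ be a variety of dimension $\le d$. By Theorem A(2) and Lemmas 4.2 and 5.1, the coefficient of $\langle\mathrm{id}_U\rangle$ in $\mu[X]$ is $1$ if $k(X)_{\rm perf}\cong N$, and is $0$ otherwise. Theorem B follows. ∎

## 6. Proof of Theorem C

We combine two known phenomena. Non-isomorphic $G$-sets can have isomorphic permutation lattices, as in work of Conlon and Scott. Also, the class of a quasi-split torus is a polynomial in $\mathbb L$ with coefficients from the Burnside ring [Rö]. We prove what we need of both.

**Two $G$-sets.** For $\ell=2,3$, let $G_\ell=(\mathbb Z/\ell)^2$. Let $S_\ell$ be the disjoint union of one free orbit and $\ell$ fixed points. Let $S'_\ell=\coprod G_\ell/J$, where $J$ runs over the $\ell+1$ subgroups of order $\ell$.

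Write $\mathbb Z[1/\ell][G_\ell/J]=\mathbb Z[1/\ell]\oplus I_J$. After inverting $\ell$, both $\mathbb Z[S_\ell]$ and $\mathbb Z[S_\ell']$ become $\mathbb Z[1/\ell]^{\ell+1}\oplus\bigoplus_JI_J$. So there is an injective equivariant map $\mathbb Z[S_\ell]\to\mathbb Z[S'_\ell]$ with finite $\ell$-primary cokernel.

The tensor product of these two complexes of length one is acyclic, because the cokernels have coprime orders. For $G=G_2\times G_3$ it is an exact sequence
$$0\to\mathbb Z[S_2\times S_3]\to\mathbb Z[S_2'\times S_3]\oplus\mathbb Z[S_2\times S_3']\to\mathbb Z[S_2'\times S_3']\to0.$$
It splits, since $H^1(G,-)$ vanishes on permutation lattices. Put
$$S=(S_2\times S_3)\sqcup(S_2'\times S_3'),\qquad S'=(S_2'\times S_3)\sqcup(S_2\times S_3').$$
Then $\mathbb Z[S]\cong\mathbb Z[S']$ as $G$-modules. However, $S$ has six fixed points and $S'$ has none.

**A curve.** Every finite abelian group is the Galois group of a regular extension of $\mathbb F_p(t)$ [FJ, §16.3]. Take such a $G$-cover of $\mathbb P^1$. Pull it back to the curve $y^r=c(t)$, where $c$ is a separable cubic and $r\in\{5,7\}\setminus\{p\}$. The result is geometrically irreducible, because $r$ is prime to $|G|=36$.

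After shrinking and extending scalars, we get a smooth geometrically connected curve $C$ over $k$ with a free $G$-action. The quotient $C/G$ has geometric genus $r-1\ge2$.

**The relation.** Let $A(G)$ be the Burnside ring. Define an additive map $e:A(G)[x]\to K_0(\mathrm{Var}_k)$ by
$$e([T]x^j)=[(C\times T)/G]\,\mathbb L^j.$$
Let $\mathrm{Ch}_{m,j}$ be the $G$-set of chains $S=I_0\supsetneq\dots\supsetneq I_m$ with $|I_m|=j$, and put
$$f_S=\sum_{m,j}(-1)^m[\mathrm{Ch}_{m,j}]\,x^j.$$

Iterate the stratification $\mathbb A^I=\coprod_{I'\subset I}\mathbb G_m^{I'}$ and twist by $C$. The twisted affine spaces are vector bundles, by Galois descent. This gives
$$[(C\times\mathbb G_m^S)/G]=e(f_S).$$
The tori $\mathbb G_m^S$ and $\mathbb G_m^{S'}$ are equivariantly isomorphic, so $e(f_S-f_{S'})=0$.

For a subgroup $H\subset G$, let $\phi_H:A(G)\to\mathbb Z$ count $H$-fixed points. These maps are jointly injective. Möbius inversion on the Boolean lattice of $H$-stable subsets gives
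$$\phi_H(f_S)=\prod_{O\in S/H}(x^{|O|}-1).$$
We have $|S/H|=\operatorname{rank}\mathbb Z[S]^H=|S'/H|$. So $f_S$ and $f_{S'}$ have the same constant term, and $f_S-f_{S'}=xg$ for some $g\in A(G)[x]$. Comparing the coefficients of $x$ gives $\phi_G(g(0))=\pm6$.

Put $\gamma=e(g)$. Then $\mathbb L\gamma=0$, and
$$\gamma\equiv\pm6\,[C/G]+\sum_{H\ne G}c_H[C/H]\pmod{\mathbb L}$$
for some integers $c_H$. By Riemann–Hurwitz, $C/H$ has larger genus than $C/G$ whenever $H\neq G$. Over $\overline k$, the genus depends only on the perfection of the function field. Theorem B over $\overline k$, with $Z=C/G$, shows that $\gamma\ne0$. ∎

## 7. Proof of Theorem D

For $k\supset\overline{\mathbb F}_p$, the map
$$K_0(\mathrm{Var}_{\overline{\mathbb F}_p})\to K_0(\mathrm{Var}_k)\quad\text{is injective.}\tag{7.1}$$
Indeed, a relation over $k$ spreads out over a finitely generated $\overline{\mathbb F}_p$-algebra, and can then be specialized at a closed point.

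We first work over $\overline{\mathbb F}_p$. We follow the Hankel determinant strategy of [LL03, LL04], with Frobenius eigenvalues in place of differential forms.

**An invariant.** Fix $\ell\ne p$ and a place of $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$ above $p$. Let $X$ be separated of finite type, with a model over $\mathbb F_q$. By Deligne's theorems, the Frobenius eigenvalues on $H^i_c(X,\overline{\mathbb Q}_\ell)$ are algebraic integers of weight $\le i$. They are divisible by $q$ if $i>\dim X$. See [De, 3.3.1] and [SGA7, XXI, §5].

For $\dim X\le d$, let $T^d(X)\subset H_c^*(X,\overline{\mathbb Q}_\ell)$ be the sum of the generalized eigenspaces whose eigenvalues have weight $d$ and are units at the chosen place. It is independent of the model, lies in degree $d$, and vanishes if $\dim X<d$. For a variety $X$, put $h(X)=\dim T^{\dim X}(X)$. This number has four properties.

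- It depends only on the perfection of the function field. This follows from the localization sequence and invariance under universal homeomorphisms.
- $h(X\times Y)=h(X)h(Y)$. This follows from the Künneth formula, since unit eigenvalues have weight at most the dimension.
- If $h(X)>0$, then $X$ is not uniruled. Indeed, $h$ does not decrease under finite extensions of the function field, while $h(Y\times\mathbb A^1)=0$.
- If $X$ is quasi-projective of even dimension $d$, then $T^{nd}(\mathrm{Sym}^nX)=\mathrm{Sym}^nT^d(X)$. This follows by taking invariants under the symmetric group.

Let $F_d\subset K_0(\mathrm{Var}_{\overline{\mathbb F}_p})$ be spanned by the varieties of dimension $\le d$. Let $\Lambda$ be the monoid ring of the multiplicative monoid of positive integers, with basis elements written $\{n\}$. It is a polynomial ring, hence a domain.

By Theorem B there is an additive map $\theta_d:F_d\to\Lambda$ with
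$$\theta_d[X]=\begin{cases}\{h(X)\}&\text{if }\dim X=d\text{ and }h(X)>0,\\0&\text{otherwise.}\end{cases}$$
These maps satisfy $\theta_{d+e}(ab)=\theta_d(a)\theta_e(b)$.

**The determinants.** Let $C/\mathbb F_p$ be the smooth projective curve $y^p-y=t+1/t+1/(t-1)$. Then $h(C)$ is its $p$-rank, which equals $2(p-1)$ by the Deuring–Shafarevich formula. Put $X=C\times C$ and $r=h(X)\ge4$. The numbers
$$h_n=h(\mathrm{Sym}^nX)=\binom{n+r-1}{n}$$
are strictly log-concave, because $h_{n+1}/h_n=(n+r)/(n+1)$ is strictly decreasing.

For $m,n\ge0$, let $\Delta_{m,n}=\det([\mathrm{Sym}^{n+i+j}X])_{0\le i,j\le m}$. It lies in $F_d$ for $d=2(m+1)(m+n)$, and
$$\theta_d(\Delta_{m,n})=\sum_\sigma\operatorname{sgn}(\sigma)\Big\{\prod_ih_{n+i+\sigma(i)}\Big\}.$$
We have $h_{n+i+j}^2>h_{n+2i}h_{n+2j}$ for $i\ne j$. So the identity permutation is the only one giving the smallest product, and $\theta_d(\Delta_{m,n})\neq0$. Since $\Lambda$ is a domain, every finite product of the $\Delta_{m,n}$ is nonzero.

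Now let $k$ be any field of characteristic $p$. These products are defined over $\mathbb F_p$. By (7.1) they are nonzero over $\overline k$, hence over $k$. So some prime ideal of $K_0(\mathrm{Var}_k)$ contains no $\Delta_{m,n}$.

Over the residue field of this prime, no Hankel determinant of $\zeta_X$ vanishes. The coefficients of a rational series eventually satisfy a linear recurrence, which would force $\Delta_{m,n}=0$ for some $m$ and $n$. So the image of $\zeta_X$ is not rational. ∎

The same proof applies to any geometrically integral quasi-projective variety over a finite subfield of $k$ that has even dimension and $h\ge2$.

## 8. Proof of Theorem E

By (7.1) we may take $k=\overline{\mathbb F}_p$. We adapt the supersingular relation used in [Jo, BCS] so that it works for every $p$.

Let $E$ be a supersingular elliptic curve and $E'$ an ordinary one. Fix a prime $\ell>48$ with $\ell\ne p$, and a nonzero point $P'\in E'[\ell]$. For nonzero $P\in E[\ell]$, put
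$$A_P=(E\times E')/\langle(P,P')\rangle.$$
Both $E$ and $E'$ embed in $A_P$, and they meet in $\langle P\rangle\subset E$.

We have $\operatorname{End}(E)/\ell=\operatorname{End}(E[\ell])$. So the elementary automorphisms of $E^2$ generate $\mathrm{SL}_4(\mathbb F_\ell)$ on $E[\ell]^2$. This group is transitive on linearly independent pairs of vectors, such as $((P,0),(0,Q))$. Hence the isomorphism class of $A_P\times A_Q$ does not depend on $P$ and $Q$, and
$$([A_P]-[A_Q])^2=0.$$

Every endomorphism of $E$ of $p$-power degree has the form $p^j\beta$ with $\deg\beta\in\{1,p\}$. There are at most $2|\operatorname{Aut}E|\le48$ such $\beta$. Since $E[\ell]$ contains $\ell+1>48$ lines, we can choose $P$ and $Q$ so that no endomorphism of $p$-power degree carries $\langle P\rangle$ to $\langle Q\rangle$.

Suppose that $[A_P]=[A_Q]$. By Theorem B, there is a purely inseparable dominant rational map from a Frobenius twist of $A_P$ to $A_Q$. After a translation it is an isogeny. Composing with a power of Verschiebung gives an isogeny $A_P\to A_Q$ of $p$-power degree.

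Since $E$ and $E'$ are not isogenous, this isogeny maps $E$ to $E$ and $E'$ to $E'$. It therefore carries $\langle P\rangle$ to $\langle Q\rangle$, a contradiction. So $[A_P]-[A_Q]\neq0$. ∎
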